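# Torus knots have no friends, and the complexity of equal 0-surgeries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two distinct knots are *friends* if their 0-surgeries are orientation-preservingly diffeomorphic. We prove that no torus knot has a friend, and that the pretzel knot $P(-2,3,7)$ has none. Hence the least crossing number of a knot with a friend is exactly 6. We also show that the least total tetrahedral complexity of two hyperbolic friends with non-diffeomorphic traces is exactly 14, a value left open by Abe, Kegel and Weiss. The proof uses positivity of instanton energy to show that, for these knots, the relative Donaldson invariant of a trace is essentially determined by its boundary.

## 1. Introduction

Write $c(K)$ for the crossing number and $t(K)$ for the least number of ideal tetrahedra triangulating $S^3\setminus K$. Write $X_n(K)$ for the $n$-trace, whose boundary is $S^3_n(K)$. Friends are *4-dimensional friends* if their 0-traces are orientation-preservingly diffeomorphic. We list pairs up to order and simultaneous mirroring.

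### Previous results

Abe, Kegel and Weiss [AKW] proved the following by computer.

- The minimum of $c(K)+c(K')$ over friends is 25.
- The minimum of $t(K)+t(K')$ over hyperbolic friends is 12, attained only by $(m224,-v3093)$.
- The minimum of $c(K)+c(K')$ over friends that are not 4-dimensional friends is 26.

They leave open the tetrahedral version of the last statement. A finite search also cannot identify the simplest knot that has a friend, because the friend may be arbitrarily complicated. For $T_{2,5}$, their search excludes friends with at most 20 crossings.

The knots previously known to have no friends are:

- the unknot, the trefoils and the figure-eight knot (Gabai [Ga]);
- the nearly fibered knots of genus one, including $5_2$ (Baldwin–Sivek [BS3]);
- most twisted Whitehead doubles, including all twist knots (Merz–Santoro [MS]).

All of these have genus at most one. Baldwin and Sivek [BS4] proved that L-space knots have no *4-dimensional* friends. They asked whether L-space knots have any friends, noting that this was open even for $T_{2,5}$. Kegel and Spreer [KS] give experimental evidence that they do not.

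### New results

**Theorem A.** *No torus knot has a friend. Neither does $P(-2,3,7)$ or its mirror.*

To my knowledge these are the first knots of genus greater than one shown to be characterized by their 0-surgeries.

**Theorem B.**

1. *The minimum of $c(K)$ over all knots that have a friend is 6.*
2. *Every hyperbolic knot that has a friend satisfies $t(K)\ge4$.*
3. *The only pair of hyperbolic friends with $t(K)+t(K')\le13$ is $(m224,-v3093)$.*
4. *The minimum of $t(K)+t(K')$ over hyperbolic friends that are not 4-dimensional friends is 14. The minimum over hyperbolic friends with non-homeomorphic traces is also 14.*

Parts 1 and 2 put no bound on the complexity of the friend. Theorem A uses no computer calculation, and Theorem B combines it with the census of [AKW]. We do not settle the question for arbitrary L-space knots.

The use of instanton energy as an obstruction goes back to Fintushel–Stern and Furuta. It was developed in Floer theory by Daemi, by Nozaki–Sato–Taniguchi, and by Daemi–Lidman–Miller Eismeier. Lemma 2 adapts [BS1, §7]. The comparison of two graded exact triangles in Lemma 3 is inspired by [BS2], and §3.4 follows [BS4]. Section 4 is in the spirit of work of Kirk–Klassen and Herald.

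## 2. A criterion

Let $E$ be the exterior of $K$, with meridian $\mu$ and longitude $\lambda$, and let $U$ be the unknot. Put $e(z)=e^{2\pi iz}$. Let $\sigma_K(z)$ be the Levine–Tristram signature at $e(z)$, with the right-handed trefoil having $\sigma_K(1/2)=-2$. At a root of $\Delta_K$ we take the average of the one-sided limits.

For a flat unitary bundle $V$ on a closed oriented 3-manifold $M$, let $\rho(M,V)$ be the Atiyah–Patodi–Singer invariant [APS]. We fix its sign by requiring
$$\rho(\partial W,V)=\operatorname{rk}(V)\operatorname{sign}(W)-\operatorname{sign}(W;V)$$
whenever $V$ extends flatly over $W$. It is additive in $V$ and constant along paths of acyclic flat bundles.

For the line bundle with holonomy $e(z)$ on $\mu$, where $0<z<1$, Casson and Gordon's formula [CG, Lemma 3.1] gives
$$\rho(S^3_0(K),z)=-\sigma_K(z),\qquad \rho(S^3_{-n}(U),z)=2nz(1-z)-1. \tag{1}$$
In the first formula $\Delta_K(e(z))\neq0$. In the second, $n>0$ and $nz\in\mathbb Z$.

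Suppose an $SO(3)$-connection on $W$ has topological energy $\kappa=-p_1/4$ and an acyclic flat limit $\alpha$ on $\partial W$. Its anti-self-duality operator has index
$$8\kappa-\tfrac32\big(\chi(W)+\operatorname{sign}(W)\big)+\tfrac12\rho(\partial W,\alpha). \tag{2}$$
The sign of the last term can be checked on a flat connection, whose index is $-\frac12(3\chi(W)+\operatorname{sign}(W;\alpha))$.

Call $r:\pi_1E\to SU(2)$ *twisted* if $r(\lambda)=-1$. Such an $r$ is irreducible, and $\operatorname{ad}r$ extends flatly over $S^3_0(K)$. Call it *low* if $\rho(S^3_0(K),\operatorname{ad}r)\le6$.

**Theorem C.** *Let $K$ be a torus knot or a hyperbolic knot, of genus $g\ge2$, with a positive lens space surgery. Suppose that $H^1(S^3_0(K);\operatorname{ad}r)=0$ for every twisted $r$, and that at most two conjugacy classes of twisted representations are low. Then $K$ has no friend.*

## 3. Proof of Theorem C

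Fix a knot $J$ and an oriented identification $S^3_0(J)=S^3_0(K)=Y$. By [Ga], $J$ has genus $g$. Let $R$ generate $H_2(Y)$. We must show that $J=K$.

### 3.1. Spin structures

**Lemma 1.** *The closed manifold $X_0(K)\cup_Y-X_0(J)$ is spin.*

*Proof.* Take $n$ large and odd. Let $\gamma\subset\partial E\subset Y$ be a curve of slope $n$, framed by $\partial E$. Attaching a 2-handle to $X_0(K)$ along $\gamma$ gives the intersection form $\left(\begin{smallmatrix}0&n\\n&n\end{smallmatrix}\right)$. Sliding $K$ over $\gamma$ shows that the new boundary is
$$M=S^3_n(K)\,\#\,S^3_{-n}(U).$$

The form is odd, so the spin structure that $X_0(K)$ induces on $Y$ does not extend over the handle. Since $\gamma$ is nonzero in $H_1(Y;\mathbb Z/2)$, the other spin structure does extend. If the lemma fails, then attaching the same handle to $X_0(J)$ gives a spin filling of $M$ with $b^+=b^-=1$. By [Lin, Theorem 5], the Manolescu correction term then satisfies $\beta(M)\ge0$.

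However, $K$ is a nontrivial Heegaard Floer L-space knot. So $M$ is an L-space, and its unique spin structure has $d=-2V_0(K)<0$ [OS, NW]. For an L-space we have $\beta=d/2$, by the Gysin sequence [Lin] and the graded isomorphism between monopole and Heegaard Floer homology. This is a contradiction. ∎

### 3.2. Framed instanton homology

We use complex coefficients. Let $\mathbf 1$ generate $I^\#(S^3)$. We denote the trivial and nontrivial $SO(3)$-bundles on $Y$ by $w=0$ and $w=\mu$, and specify bundles on cobordisms by surfaces $\nu$. We need four published facts.

**(I1)** [Sc, §7.5; BS1, §7]. For every knot $N$ and $n\ge0$ there is an exact triangle of 2-handle cobordism maps
$$I^\#(S^3)\xrightarrow{F_n}I^\#(S^3_n(N))\xrightarrow{G_n}I^\#(S^3_{n+1}(N))\xrightarrow{H_n}I^\#(S^3).$$
For $n=0$ there is one for each bundle $w$ on the 0-surgery. The cobordisms underlying $F_0,G_0,\dots,G_{n-1}$ compose to the punctured manifold $X_n(N)\#n\overline{\mathbb{CP}}{}^2$. In it, $R=\Sigma-e_1-\dots-e_n$, where $\Sigma$ is a capped Seifert surface and the $e_j$ are the exceptional classes.

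**(I2)** [Sc, §7.3]. The groups are relatively $\mathbb Z/4$-graded, and absolutely graded for trivial bundles. A cobordism $(W,\nu)$ between homology spheres has degree
$$-\tfrac32(\chi(W)+\operatorname{sign}(W))+2\nu^2\pmod 4.$$
Degrees are defined by indices. They therefore make sense for zero maps, and they add under composition.

**(I3)** [BS1, Theorem 1.16]. If $b_1(W)=0$, then $I^\#(W,\nu)$ is a finite sum of maps $I^\#(W,\nu;s)$, indexed by homomorphisms $s:H_2(W)\to\mathbb Z$, with these properties.

- For a surface class $h$ in the outgoing end, the summand for $s$ lands in the generalized $s(h)$-eigenspace of the operator of $h$.
- A nonzero summand satisfies $|s(S)|+S^2\le2g(S)-2$ for every connected surface $S$ of positive genus and positive square.
- The composite of two summands is the sum of the summands of the composite cobordism whose $s$ restricts to the two given homomorphisms.
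- On a blow-up with exceptional class $e$, the summand for $s$ is $\pm\frac12I^\#(W,\nu;s|_W)$ if $s(e)=\pm1$, and zero otherwise.
- Adding a closed surface to $\nu$ changes each summand only by a sign.

**(I4)** [BS1, Theorem 1.15]. Suppose a nontrivial knot $N$ has a positive surgery that is an instanton L-space, meaning $\dim I^\#=|H_1|$. Then $N$ is fibered and strongly quasipositive. Moreover, $S^3_r(N)$ is an instanton L-space exactly when $r\ge2g(N)-1$. Lens spaces are instanton L-spaces, so this applies to $K$.

For $N\in\{K,J\}$, let $v_k$ be the component of $F_0(\mathbf 1)\in I^\#(Y,w)$ in the generalized $2k$-eigenspace of the operator of $R$. It is the image of $\mathbf 1$ under the summand with $s(R)=2k$.

Call $(N,w)$ *full* if $v_k\ne0$ for all $|k|\le g-1$. By the last property in (I3), this does not depend on the extension of $w$ over the trace.

**Lemma 2.** *(a) Both $(K,0)$ and $(K,\mu)$ are full.*

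*(b) If $(N,\mu)$ is full, then $\dim I^\#(S^3_{2g-1}(N))=\dim I^\#(Y,\mu)-(2g-1)$.*

*Proof.* (a) Put $n=2g-2>0$. By (I4), $S^3_{n+1}(K)$ is an instanton L-space and $S^3_n(K)$ is not. Exactness gives $F_n\neq0$. By the adjunction inequality, the only nonzero summand of $F_n$ has $s(\Sigma)=0$.

Extend the bundle defining $F_n$ over $W=X_n(K)\#n\overline{\mathbb{CP}}{}^2$. By adding $e_1$ or not, we can make it restrict to either bundle on $Y$. Given $|k|\le g-1$, choose $s$ with
$$s(\Sigma)=0,\qquad s(e_j)=\pm1,\qquad s(R)=2k.$$
The corresponding summand for $W$ is $\pm2^{-n}F_n\neq0$.

By Mayer–Vietoris, any $s'$ agreeing with $s$ on both sides of $Y$ has the form $s'(h)=s(h)+m\,(R\cdot h)$ with $m\in\mathbb Z$. Then $s'(\Sigma)=mn$, so its summand vanishes unless $m=0$. The composition law now expresses $\pm2^{-n}F_n(\mathbf 1)$ as the image of $v_k$ under a linear map. Hence $v_k\neq0$.

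(b) On $X_{2g-1}(N)$, no $s$ satisfies the adjunction inequality. The blow-up and composition laws therefore show that $G_{2g-2}\circ\dots\circ G_0$ kills every $v_k$. Its kernel thus has dimension at least $2g-1$.

Each of its $2g-1$ factors has kernel of dimension at most one, so each has kernel of dimension exactly one. By exactness, each factor is then surjective. ∎

**Lemma 3.** *The map $F_0:I^\#(S^3)\to I^\#(Y,\mu)$ for the knot $J$ is nonzero.*

*Proof.* For $N\in\{K,J\}$ and each $w$, grade $I^\#(Y,w)$ so that the map $F_0$ for $N$ has degree zero.

This grading is the same for both knots. To see this, cap off both traces with $-X_0(J)$. Both closed manifolds have Euler characteristic 4 and signature 0, and both are spin by Lemma 1. By (I2), the two composites have the same degree.

Let $d_w$ be the degree of $G_0$. In $X_1(N)\#\overline{\mathbb{CP}}{}^2$ the class $R=\Sigma-e_1$ is characteristic, so $\nu^2\equiv w\cdot R\pmod2$. Applying (I2) to $G_0F_0$ gives
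$$d_0\equiv1,\qquad d_\mu\equiv3\pmod4.$$
The cobordism defining $H_0$ has $\chi=1$ and signature $-1$, so $H_0$ has even degree.

For a $\mathbb Z/4$-graded space $V$, put $\chi_4(V)=\sum_j i^j\dim V_j$. If $F_0\ne0$, then $G_0$ is surjective with a one-dimensional kernel in degree zero. If $F_0=0$, then $G_0$ is injective with a one-dimensional cokernel in even degree. Thus
$$\chi_4\big(I^\#(S^3_1(N))\big)=i^{d_w}\Big(\chi_4\big(I^\#(Y,w)\big)-\varepsilon_w(N)\Big),$$
where $\varepsilon_w(N)=1$ in the first case and $\varepsilon_w(N)=\pm i$ in the second. Comparing the two bundles gives
$$\varepsilon_0(N)+\varepsilon_\mu(N)=\chi_4\big(I^\#(Y,0)\big)+\chi_4\big(I^\#(Y,\mu)\big).$$
The right side is independent of $N$. The left side equals 2 for $K$, by Lemma 2(a). Hence $\varepsilon_0(J)=\varepsilon_\mu(J)=1$. ∎

### 3.3. The energy argument

**Lemma 4.** *The pair $(J,\mu)$ is full.*

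*Proof.* Let $I(Y,\mu)$ be Floer's unframed instanton homology of the admissible bundle $\mu$, defined with the determinant-one gauge group [Do]. It is relatively $\mathbb Z/8$-graded. The critical points are the conjugacy classes of twisted representations. They are nondegenerate by hypothesis, and hence finite in number.

A trace $X$ bounded by $Y$, together with an extension $\nu$ of the bundle, has a homogeneous relative invariant $\theta(X,\nu)\in I(Y,\mu)$. It counts instantons of index zero.

The cobordism defining the framed map of $X$ is the boundary sum $X\natural(T^3\times[0,1])$. Cut it along a parallel copy of $Y$. The gluing theorem gives
$$I^\#(X,\nu)(\mathbf 1)=\Psi\big(\theta(X,\nu)\big), \tag{3}$$
where $\Psi:I(Y,\mu)\to I^\#(Y,\mu)$ is induced by the 1-handle cobordism $Y\sqcup T^3\to Y\#T^3$. The linear map $\Psi$ does not depend on $(X,\nu)$.

Choose extensions $\nu_J,\nu_K$ and consider
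$$\theta_J=\theta(X_0(J),\nu_J),\quad \theta_K=\theta(X_0(K),\nu_K),\quad\theta_K'=\theta(X_0(K),\nu_K+R).$$
All three are nonzero, by (3) and Lemmas 2(a) and 3. The degrees of $\theta_K$ and $\theta'_K$ differ by $2(2\nu_K\cdot R+R^2)\equiv4\pmod 8$.

A 0-trace has $\chi=2$ and signature 0. By (2), a connection of index zero on it with limit $r$ has
$$\kappa=\frac{6-\rho(Y,\operatorname{ad}r)}{16}.$$
For the finitely many $r$ that are not low, these numbers are negative, and hence less than some $-\epsilon<0$.

Instantons have $\kappa\ge0$. Choose the perturbations needed for transversality so that they leave the critical points unchanged, and so small that solutions for all three pairs $(X,\nu)$ have $\kappa>-\epsilon$. Then all three classes are represented by linear combinations of low generators. They therefore span a space of dimension at most two.

Since $\theta_K$ and $\theta_K'$ have different degrees, they form a basis of this space. The nonzero homogeneous class $\theta_J$ must be a nonzero multiple of one of them. Equation (3) and Lemma 2(a) now show that $(J,\mu)$ is full. ∎

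### 3.4. Identifying the knot

Applying Lemma 2(b) to both knots gives
$$\dim I^\#(S^3_{2g-1}(J))=\dim I^\#(S^3_{2g-1}(K))=2g-1.$$
By (I4), $J$ is fibered and strongly quasipositive, as is $K$. Both knots therefore support the tight contact structure [He] and have right-veering monodromy [HKM].

We use two results of [BS4].

- If a hyperbolic fibered knot has right-veering monodromy, its pseudo-Anosov map extends over the puncture to a pseudo-Anosov map of the closed fiber. In particular, its 0-surgery is hyperbolic (Theorem 2.4 and Corollary 2.5 there).
- For a hyperbolic L-space knot, the puncture is the only fixed point of this extension (Lemma 2.7 and Proposition 2.9 there).

Thus $Y$ is hyperbolic if $K$ is hyperbolic. If $K=T_{p,q}$, then $Y$ is Seifert fibered over the hyperbolic orbifold $S^2(p,q,pq)$. In both cases $Y$ contains no embedded incompressible torus.

It follows that the monodromy of $J$ is not reducible. Indeed, reducing curves would remain essential after capping the single boundary component, and would sweep out such a torus. So $J$ is a torus knot or hyperbolic, and the geometry of $Y$ shows that it is of the same type as $K$.

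If both are torus knots, they are positive and have the same Alexander polynomial. Hence $J=K$.

Suppose both are hyperbolic. Since $b_1(Y)=1$, the fibration of $Y$ is unique up to isotopy and coorientation. After reversing the orientation of $J$ if necessary, the two closed monodromies are conjugate mapping classes. Their pseudo-Anosov representatives are then conjugate by an orientation-preserving homeomorphism.

This homeomorphism takes the puncture of $J$ to a fixed point, which must be the puncture of $K$. The knot complements are therefore orientation-preservingly homeomorphic, and $J=K$ by [GL]. This proves Theorem C. ∎

## 4. Computing the ρ-invariants

### 4.1. A variation formula

Let $T$ be the boundary torus of a knot exterior, and let $D$ be the solid torus that fills $\lambda$. Fix a rational number $0<\delta<1/2$. For $(x,y)\in(\delta,1-\delta)\times\mathbb R$, let $A(x,y)$ be the constant diagonal $U(3)$-connection on $T$, affine in $(x,y)$, with holonomies
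$$\mu\mapsto\operatorname{diag}\big(e(\delta+x),e(\delta-x),e(\delta)\big),\qquad\lambda\mapsto\operatorname{diag}\big(e(-y),e(y),1\big).$$
This connection is acyclic. When $y\in\mathbb Z$, it extends to an acyclic flat connection on the trivial bundle over $D$, because the loop $\operatorname{diag}(e^{i\vartheta},e^{-i\vartheta},1)$ is null-homotopic in $U(3)$.

**Lemma 5.** *Let $M$ be a compact oriented 3-manifold with oriented boundary $T$. Let $V_s$, $0\le s\le1$, be a smooth path of acyclic flat $U(3)$-connections on $M$ with boundary values $A(x(s),y(s))$. If $y(0),y(1)\in\mathbb Z$, then*
$$\rho(M\cup D,V_1)-\rho(M\cup D,V_0)=4\int(1-2x)\,dy.$$

*Proof.* **Step 1: the left side depends only on the path $c=(x,y)$.** Consider a path of connections with flat acyclic ends on a closed 3-manifold. The APS theorem on the cylinder expresses the change in $\rho$ as
$$C_1\cdot(\text{spectral flow})+C_2\int\operatorname{tr}(\mathcal F\wedge\mathcal F). \tag{4}$$
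Here $C_1,C_2$ are universal constants, the spectral flow is that of the odd signature operator, and $\mathcal F$ is the curvature on the cylinder.

Choose connections $B_s$ on $D$ that equal $A(c(s))$ near $T$ and are flat for $s=0,1$. Attach a cylindrical end to $D$. The operators are Fredholm, because $A(c(s))$ is acyclic. So (4) defines a number $\Phi(B)$.

On $M$ with a cylindrical end, the operators of the $V_s$ are invertible and the integrand in (4) vanishes. Glue $M$ to $D$ along a long neck. The splitting theorem for spectral flow [CLM] applies with no Maslov term, since the tangential operators are invertible. It shows that the left side of the lemma equals $\Phi(B)$.

Two choices $B,B'$ for the same $c$ glue to a path on $D\cup-D=S^1\times S^2$, where all $\rho$-invariants vanish. Hence $\Phi(B)=\Phi(B')$. We obtain a function $\Phi(c)$ on all paths whose ends have integer heights.

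**Step 2: the form of $\Phi$.** The function $\Phi$ is additive under concatenation. It vanishes on horizontal paths at integer height, where every $B_s$ can be taken flat and acyclic. It is invariant under $y\mapsto y+1$, which is realized by a gauge transformation of $D$.

Under a homotopy of $c$ fixing its ends, the spectral flow is unchanged. By Stokes' theorem, the integral changes by an integral over $[0,1]^2\times T$, which is a fixed multiple of the signed area swept out. So for some constant $b$, the quantity $\Phi(c)-b\int_cx\,dy$ depends only on the endpoints. The preceding three properties then give
$$\Phi(c)=\int_c(a+bx)\,dy$$
for a constant $a$.

**Step 3: the constants.** Take $n$ large with $n\delta\in\mathbb Z$. Let $M$ be the solid torus with meridian $n\mu+\lambda$. Then $M\cup D=-S^3_n(U)=S^3_{-n}(U)$, because the two solid tori have exchanged their usual sides.

The segment $y=nx-k$, for $k/n\le x\le(k+1)/n$, extends over $M$ as a path of acyclic flat connections whenever it lies in the strip. Put $f(z)=2nz(1-z)-1$. By (1), $\Phi$ of this segment is the change in $f(\delta+x)+f(1+\delta-x)$. The differential of this function is
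$$4n(1-2x)\,dx=4(1-2x)\,dy.$$
Using two values of $k$ gives $a=4$ and $b=-8$. ∎

### 4.2. Arcs of representations

Conjugate a noncentral representation $r:\pi_1E\to SU(2)$ so that
$$r(\mu)=\operatorname{diag}(e^{i\pi x},e^{-i\pi x}),\qquad r(\lambda)=\operatorname{diag}(e^{-i\pi y},e^{i\pi y}),\qquad0<x<1.$$
Along a path we lift $y$ continuously to $\mathbb R$. Twisted representations are those with $y$ an odd integer.

An irreducible $r$ is *$\lambda$-regular* if $H^1(E;\operatorname{ad}r)$ is one-dimensional and $dy\ne0$ on it. For a twisted $\lambda$-regular $r$, Mayer–Vietoris gives $H^1(S^3_0(K);\operatorname{ad}r)=0$.

**Proposition 6.** *Let $r_s$, $0\le s\le 1$, be a smooth path of representations. Suppose $r_0$ is abelian, $y(0)=0$, and $e(x(0))$ is a simple root of $\Delta_K$. Suppose $r_s$ is $\lambda$-regular for $s>0$, and $r_1$ is twisted. Then*
$$\rho(S^3_0(K),\operatorname{ad}r_1)=-2\sigma_K(x(0))+4\int(1-2x)\,dy.$$

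*Proof.* Take a deficiency-one Wirtinger presentation, and delete the column of $\mu$ from its Fox matrix. Let $D_s(\tau)$ be the determinant of the result, evaluated in $\operatorname{ad}r_s$ tensored with the character $\mu\mapsto\tau$.

For $s>0$, the twisted Alexander invariant $D_s(\tau)/\det(\tau\operatorname{ad}r_s(\mu)-1)$ has a simple zero at $\tau=1$. This is Yamaguchi's theorem for $\lambda$-regular representations [Ya]. The denominator also has a simple zero, so $D_s$ vanishes to order exactly two.

The same holds at $s=0$. Indeed, with $\omega=e(x(0))$, we have up to a unit
$$D_0(\tau)=\Delta_K(\tau)\Delta_K(\omega\tau)\Delta_K(\omega^{-1}\tau).$$
Thus $D_s(\tau)/(\tau-1)^2$ is continuous and nonzero along $[0,1]\times\{1\}$. By compactness, for small rational $\delta>0$ all the bundles $V_s=\operatorname{ad}r_s\otimes e(\delta)$ are acyclic on $E$. Lemma 5 applies to them.

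By (1), for small $\delta$,
$$\rho(S^3_0(K),V_0)=-\sigma_K(\delta)-\sigma_K(x(0)+\delta)-\sigma_K(x(0)-\delta)=-2\sigma_K(x(0)).$$
At the other end, $\operatorname{ad}r_1$ is acyclic on $S^3_0(K)$. A sufficiently small twist therefore does not change its $\rho$-invariant. ∎

**Corollary 7.** *The two representation-theoretic hypotheses of Theorem C hold if $K$ satisfies the following conditions.*

- **(H1)** *The roots of $\Delta_K$ on the unit circle are simple. The least $x_1>0$ with $\Delta_K(e(x_1))=0$ satisfies $x_1\le1/10$. Away from roots, $\sigma_K<0$ on $(x_1,1/2]$.*
- **(H2)** *For every irreducible $SU(2)$-representation $r$, the space $H^1(E;\operatorname{ad}r)$ is one-dimensional, and on it $dx\ne0$ and $dy/dx\ge10$.*

*Proof.* By (H2), every irreducible representation is $\lambda$-regular. This gives the required vanishing of $H^1$.

Also by (H2), the irreducible characters form a smooth semialgebraic 1-manifold with local coordinate $x$. Each component is therefore an open arc on which $x$ and $y$ increase together. Its lower end is an abelian character at a root $e(x_0)$ of $\Delta_K$ [Kl]. Exactly one arc of irreducible $SU(2)$-characters ends at a given simple root [HPS].

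Let $r$ be twisted with $x(r)\le1/2$. Follow its arc from the lower end $x_0$, starting with $y=0$. Then $y(r)$ is a positive odd integer, and the integral in Proposition 6 is positive.

The signature jumps by $\pm2$ at a simple root. So (H1) gives $\sigma_K(x_1)=-1$, and $\sigma_K\le-3$ at every other root in $(0,1/2)$. If $x_0\ne x_1$, it follows that $\rho>6$.

If $x_0=x_1$, then $x\le(1+y)/10$ along the arc. When $y(r)\ge3$, this gives
$$\rho\ge2+4\int_0^3\Big(1-\frac{1+y}5\Big)dy=8.$$

So at most one low class has $x\le1/2$, namely the point $y=1$ on the first arc. Tensoring with the character $\mu\mapsto-1$ preserves $r(\lambda)$ and $\operatorname{ad}r$, and replaces $x$ by $1-x$. There are therefore at most two low classes in all. ∎

For example, $T_{2,5}$ has six twisted classes. Their $\rho$-invariants are $24/5$, $36/5$ and $8$, each occurring twice.

## 5. Proof of Theorem A

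Having a friend is invariant under mirroring, and [Ga] covers the unknot and the trefoils. Positive torus knots have positive lens space surgeries. So does the hyperbolic knot $P(-2,3,7)$, with slopes 18 and 19. It remains to verify (H1) and (H2) for these knots.

### 5.1. Torus knots

Let $K=T_{p,q}$ be positive of genus $g\ge2$, and put $N=pq$. Then $N\ge10$.

**(H1).** The roots of $\Delta_K$ are simple $N$-th roots of unity, and $x_1=1/N$. Let
$$\Gamma=\{iq+jp:\ i,j\ge1\}.$$
The standard signature formula [Li] counts the numbers $i/p+j/q$ with $0<i<p$ and $0<j<q$. Each counts $-1$ if it lies in $(x,x+1)$, and $+1$ otherwise. These $2g$ numbers are symmetric about 1. So for $m/N<x<(m+1)/N$,
$$-\tfrac12\sigma_K(x)=\big|\Gamma\cap[N-m,N-1]\big|-\big|\Gamma\cap[1,m]\big|.$$

Let $1\le m\le N-2$, and let $c\geq0$ be the largest multiple of $p$ with $c\le N-m-2$. Then $c\ge N-m-1-p$. Since $\min\Gamma=p+q$, adding $c$ injects $\Gamma\cap[1,m]$ into $\Gamma\cap[N-m,N-2]$.

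Moreover $N-1\in\Gamma$: choose $0<i<p$ with $iq\equiv-1\pmod p$. Hence $\sigma_K(x)\le-2$.

**(H2).** Write $\pi_1E=\langle a,b\mid a^p=b^q\rangle$, with $\mu=a^ub^v$ and $uq+vp=1$. An irreducible $r$ sends the center to $\pm1$. Therefore
$$\dim H^1(E;\operatorname{ad}r)=\dim H^1(\mathbb Z/p*\mathbb Z/q;\operatorname{ad}r)=2+2-3=1.$$

Deform $r$ by varying the angle $\psi\in(0,\pi)$ between the axes of $r(a)$ and $r(b)$. If their eigenvalues are $e^{\pm i\alpha}$ and $e^{\pm i\beta}$, then
$$\cos\pi x=\cos u\alpha\cos v\beta-\sin u\alpha\sin v\beta\cos\psi.$$
Neither $r(a)^u$ nor $r(b)^v$ is central, since $\gcd(u,p)=\gcd(v,q)=1$. Thus $dx/d\psi\ne0$. Finally, $\mu^N\lambda$ is central, so $dy/dx=N\ge10$.

### 5.2. The knot $P(-2,3,7)$

**(H1).** The polynomial $\Delta_K(-t)$ is Lehmer's polynomial. It is irreducible and has eight roots on the unit circle. Since $\sigma_K(1/2)=-8$, each of the four jumps in $(0,1/2)$ equals $-2$. Also
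$$\Delta_K(e^{i\vartheta})=1-2\cos\vartheta+2\cos2\vartheta-2\cos4\vartheta+2\cos5\vartheta.$$
This equals 1 at $\vartheta=0$ and $3-2\sqrt3<0$ at $\vartheta=\pi/6$. Hence $x_1<1/12$.

**(H2).** Clay and Watson's presentation [CW] (see also [Va, §2.3]) is
$$\pi_1E=\langle a,b\mid a^2b^{-1}a^2=b^2ab^2\rangle,$$
with $\mu=a^{-1}b^2$ and $\mu^{19}\lambda=ab^{-1}a^2b^{-1}a^2$. Conjugating by $a$ and using the relation, we may instead take
$$\mu=b^2a^{-1},\qquad\gamma:=\mu^{18}\lambda=a^2ba.$$

Write $a,b$ also for their images under an irreducible $SU(2)$-representation. Put
$$\xi=\operatorname{tr}a,\quad\eta=\operatorname{tr}b,\quad\zeta=\operatorname{tr}ab,\quad P=\operatorname{tr}a^2b^{-1},\quad Q=\operatorname{tr}ab^2=\eta\zeta-\xi.$$
The identity $ghg=\operatorname{tr}(gh)g-h^{-1}$ and Cayley–Hamilton turn the relation into
$$P(\xi a-1)-b=Q(\eta b-1)-(\xi-a).$$
The matrices $1,a,b$ are linearly independent. So $P\xi=1$, $Q\eta=-1$ and $P=Q+\xi$. With $u=\xi^2$, we obtain $u>0$, $u\ne1$ and
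$$\eta=\frac{\xi}{u-1},\qquad\zeta=\frac{u-1}{u}=\frac1{\xi\eta}.$$

The same calculation holds for first-order deformations. Since $(\xi,\eta,\zeta)$ are local coordinates on the irreducible characters of the free group, $d\xi$ is injective on $H^1(E;\operatorname{ad}r)$. Poincaré duality gives $\dim H^1\ge1$, so the dimension is exactly one.

The peripheral traces are
$$m=\operatorname{tr}\mu=\frac{\xi^3}{(u-1)^2}-\xi-\frac1\xi,\qquad\ell=\operatorname{tr}\gamma=\frac{(u-1)^2}u-\frac u{u-1}.$$
Differentiating gives
$$\frac{dm}{d\xi}=-\frac{B}{u(u-1)^3},\qquad\eta\,\frac{d\ell}{d\xi}=\frac{2A}{u(u-1)^3},$$
where
$$A=u^4-2u^3+u^2+2u-1,\qquad B=u^2(u+3)+(u-1)^4>0.$$
In particular $dx\ne0$.

Modulo scalar matrices, $\mu\equiv a+\eta\,ba^{-1}$ and $\gamma=\zeta a^2-ab^{-1}\equiv\eta^{-1}a+ba^{-1}$. Thus $\mu\equiv\eta\gamma$. Put $\varphi=18x-y$. Then $m=2\cos\pi x$, $\ell=2\cos\pi\varphi$ and $\sin\pi x=\eta\sin\pi\varphi$. Hence
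$$\frac{dy}{dx}=18-\frac{d\varphi}{dx}=18-\eta\frac{d\ell}{dm}=18+\frac{2A}B.$$
(As a check, the limits at $u=0,1,\infty$ are the known boundary slopes $16$, $37/2$ and $20$.) Finally,
$$4B+A=u^2(5u^2-14u+10)+(27u^2-14u+3)>0,$$
because both quadratics have negative discriminant. So $dy/dx>10$.

Corollary 7 and Theorem C now prove Theorem A. ∎

## 6. Proof of Theorem B

**Part 1.** Up to mirroring, the knots with at most five crossings are the unknot, $3_1$, $4_1$, $5_2$ and $T_{2,5}$. None has a friend, by [Ga], [BS3] and Theorem A. The six-crossing knot $K6a1$ has the friend $19nh\_78$ [AKW].

**Part 2.** Up to mirroring, the hyperbolic knots with $t\le3$ are $4_1$, $5_2$ and $P(-2,3,7)$ [CDW]. None has a friend, by the same three results.

**Part 3.** Suppose $t(K)+t(K')\le13$. By part 2, both complexities are at most 9. So the pair appears in Table 1 of [AKW], by Theorem 1.4 there.

One member has $t\le6$. Ignoring mirrors, the entries of that table with such a member are as follows. Here $m199$, $m201$ and $m224$ each have $t=5$ [CDW].

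| Pair | $t(K)+t(K')$ |
|---|---|
| $m224$, $v3093$ | 12 |
| $m199$, $o9\_34801$ | 14 |
| $m201$, $o9\_34818$ | 14 |
| $s239$, $t11441$ | 14 |
| $s912$, $19nh\_78$ | at least 16 |

Only the first has sum at most 13.

**Part 4.** The pair in part 3 has diffeomorphic traces [AKW], so both minima are at least 14. The friends $K12n309$ and $-K14n14254$ have non-homeomorphic traces [AKW]. Their complements are $v3195$ and $v2508$, each with $t=7$. Both minima therefore equal 14. ∎

## References

- [AKW] T. Abe, M. Kegel, N. Weiss, *Complexity of equal 0-surgeries*, arXiv:2401.06015.
- [APS] M. Atiyah, V. Patodi, I. Singer, *Spectral asymmetry and Riemannian geometry I–III*, Math. Proc. Cambridge Philos. Soc. (1975–76).
- [BS1] J. Baldwin, S. Sivek, *Instantons and L-space surgeries*, arXiv:1910.13374.
- [BS2] J. Baldwin, S. Sivek, *Framed instanton homology and concordance, II*, arXiv:2206.11531.
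- [BS3] J. Baldwin, S. Sivek, *Zero-surgery characterizes infinitely many knots*, arXiv:2211.04280.
- [BS4] J. Baldwin, S. Sivek, *L-spaces and knot traces*, arXiv:2501.00914.
- [CDW] P. Callahan, J. Dean, J. Weeks, *The simplest hyperbolic knots*, J. Knot Theory Ramifications 8 (1999).
- [CG] A. Casson, C. Gordon, *On slice knots in dimension three*, Proc. Sympos. Pure Math. 32 (1978).
- [CLM] S. Cappell, R. Lee, E. Miller, *Self-adjoint elliptic operators and manifold decompositions I, II*, Comm. Pure Appl. Math. 49 (1996).
- [CW] A. Clay, L. Watson, *Left-orderable fundamental groups and Dehn surgery*, arXiv:1009.4176.
- [Do] S. Donaldson, *Floer homology groups in Yang–Mills theory*, Cambridge University Press, 2002.
- [Ga] D. Gabai, *Foliations and the topology of 3-manifolds III*, J. Differential Geom. 26 (1987).
- [GL] C. Gordon, J. Luecke, *Knots are determined by their complements*, J. Amer. Math. Soc. 2 (1989).
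- [He] M. Hedden, *Notions of positivity and the Ozsváth–Szabó concordance invariant*, J. Knot Theory Ramifications 19 (2010).
- [HKM] K. Honda, W. Kazez, G. Matić, *Right-veering diffeomorphisms of compact surfaces with boundary*, Invent. Math. 169 (2007).
- [HPS] M. Heusener, J. Porti, E. Suárez Peiró, *Deformations of reducible representations of 3-manifold groups into $SL_2(\mathbb C)$*, J. Reine Angew. Math. 530 (2001).
- [Kl] E. Klassen, *Representations of knot groups in $SU(2)$*, Trans. Amer. Math. Soc. 326 (1991).
- [KS] M. Kegel, J. Spreer, *The search for exotic knot traces*, arXiv:2603.22438.
- [Li] R. Litherland, *Signatures of iterated torus knots*, Lecture Notes in Math. 722 (1979).
- [Lin] F. Lin, *The surgery exact triangle in Pin(2)-monopole Floer homology*, arXiv:1504.01993.
- [MS] A. Merz, D. Santoro, *Zero-surgery characterises Whitehead doubles*, arXiv:2610.10338.
- [NW] Y. Ni, Z. Wu, *Cosmetic surgeries on knots in $S^3$*, J. Reine Angew. Math. 706 (2015).
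- [OS] P. Ozsváth, Z. Szabó, *On knot Floer homology and lens space surgeries*, Topology 44 (2005).
- [Sc] C. Scaduto, *Instantons and odd Khovanov homology*, arXiv:1401.2093.
- [Va] K. Varvarezos, *Representations of the (−2,3,7)-pretzel knot and orderability of Dehn surgeries*, arXiv:1911.11745.
- [Ya] Y. Yamaguchi, *A relationship between the non-acyclic Reidemeister torsion and a zero of the acyclic Reidemeister torsion*, Ann. Inst. Fourier 58 (2008).
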